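\documentclass{amsart}
\usepackage{amssymb}
\usepackage[inline]{enumitem}
\setlist[enumerate]{label=\textnormal{\bfseries(\alph*)}, leftmargin=*, nosep}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{theorem*}{Theorem}
\def\R{\mathbb R}
\def\g{\bar g}
\def\p{\partial}
\def\na{\nabla}
\def\ep{\varepsilon}
\def\Imm{\operatorname{Imm}}
\def\vol{\operatorname{vol}}
\def\Tr{\operatorname{Tr}}
\def\diam{\operatorname{diam}}
\def\Fl{\operatorname{Fl}}

\title[Mumford's conjecture in dimensions six and seven]{Mumford's completeness conjecture up to dimension six, and in dimension seven for Euclidean targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Sobolev metrics with constant coefficients and of high order on the space of immersions $M\to N$ are metrically and geodesically complete, and that minimizing geodesics exist. Here $M$ is any closed manifold of dimension at most six and $N$ is any manifold of bounded geometry. For Euclidean $N$ dimension seven is included. The proof rests on an estimate, valid in all dimensions, for the scale at which the pull-back metric is almost flat.
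\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Background}

Reparametrization invariant Sobolev metrics on spaces of immersions are the basic Riemannian structures of shape analysis \cite{BHM11}. Bauer, Harms, and Michor \cite{BHM20} showed that their geodesic equations are locally well posed in great generality. Around 2013 Mumford conjectured that geodesics exist for all time if the order of the metric is high enough; see \cite{BMW} for the history.

For closed curves this is known. Bruveris, Michor, and Mumford \cite{BMM14} treated plane curves, and Bruveris \cite{Br15} added metric completeness and minimizing geodesics. Manifold-valued curves and fractional orders followed in \cite{BMM23} and \cite{BHeM}. These proofs use that the Sobolev constants of a curve depend only on its length. Nothing of the kind holds in higher dimension, an obstacle already pointed out in \cite{BMM14}.

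Bauer, Maor, and Wirth \cite{BMW} recently constructed complete metrics on surfaces in $\R^d$. They weight the metric by the mean curvature, which gives access to the Michael--Simon inequality. They leave open whether the unweighted metrics are complete, and they single out curved ambient spaces as a further difficulty.

\subsection*{Contribution}

We consider the unweighted metrics
\begin{equation}\label{eq:G}
G_f(h,h)=\sum_{j=0}^k c_j\int_M|\na^jh|^2\vol^{f^*\g},
\qquad c_j\ge0,\quad c_0,c_k>0 .
\end{equation}

\begin{theorem*}
Let $M$ be a closed manifold of dimension $m$. Let $(N,\g)$ be complete, with bounded sectional curvature and positive injectivity radius. Assume that $m\le6$, or that $m\le7$ and $N=\R^d$. Then for every integer $k>\frac32m+5$ the space $(\Imm^k(M,N),G)$ of $H^k$ immersions is metrically and geodesically complete, and any two points in the same component are joined by a minimizing geodesic. Geodesics with smooth initial data stay smooth for all time.
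\end{theorem*}

This combines Theorem~\ref{thm:complete} and Corollary~\ref{cor:flat}. Some comments on the proof and its scope are in order.

\begin{itemize}
\item
We attach to $g=f^*\g$ a radius $\rho$ below which the Cartan development of every loop almost closes up. It controls the Sobolev constants: $\|h\|_{C^n}\le C\rho^{-m/2}\|h\|_{H^k}$. The main estimate, Theorem~\ref{thm:apriori}, is
\[
|\p_t\log\rho|\le C\rho^3\,\|\p_tf\|_{C^{m+4}} .
\]
It holds in all dimensions and involves no bound on the second fundamental form. The two powers of $\rho$ balance exactly in dimension six.

\item
The factor $\rho^3$ comes from the loop that realizes $\rho$. Lemma~\ref{lem:selection} shows that this loop is almost tangent to one factor of any almost parallel splitting of $TM$. This leads to the factor $\rho^2$. The last power, which is the one needed in dimensions six and seven, is obtained in Theorem~\ref{thm:second} by an induction over slowly varying subbundles.

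\item
Section~\ref{sec:extremal} is a quantitative relative of classical facts: the de Rham splitting and the structure of affine holonomy groups \cite[Chapter~IV]{KN}, and the theorem of Nomizu and Ozeki \cite{NO} on tensors with a vanishing higher derivative. The charts in Lemma~\ref{lem:sobolev} are the distance coordinates of \cite{BGP}. The passage from uniform bounds to completeness follows \cite{Br15,BMM23,BMW}, and persistence of regularity follows \cite{EM70}.

\item
We do not settle the conjecture in the remaining dimensions. There we obtain only a continuation criterion, Corollary~\ref{cor:all}. The bound on $k$ is not claimed to be optimal. We also make no claim about the metrics of \cite{BHM20} that are defined by powers of the Laplacian, since these do not control \eqref{eq:G} uniformly in $f$.
\end{itemize}

\section{Developments of loops}

\subsection{Setting}\label{sec:setting}

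Throughout, $M$ is closed and connected, $m=\dim M$, and $N$ is as in the theorem, of dimension $d$. We write $g=f^*\g$. The symbol $\na$ denotes the connections induced by $g$ and $\g$, and $R$ is the curvature of $g$. Tensors carry the Hilbert--Schmidt norm. Constants $C,c>0$ depend only on $m$ and $N$, and on $k$ and the $c_j$ where $G$ is involved.

We write $\|h\|_f=G_f(h,h)^{1/2}$. Integration by parts gives $\|\na^jh\|_{L^2}^2\le C\|\na^{j-1}h\|_{L^2}\|\na^{j+1}h\|_{L^2}$. Hence $\|\na^jh\|_{L^2}\le C\|h\|_f$ for all $j\le k$.

Fix a small $\rho_0\in(0,1]$ depending on $N$. By radial parallel transport, every ball of radius $r\le\rho_0$ in $N$ carries an orthonormal frame $(\xi_\mu)$ with $|\na\xi_\mu|\le Cr$. For $N=\R^d$ we use a constant frame.

\subsection{The flatness radius}

A loop is an $H^1$ curve $c\colon[0,1]\to M$ with $c(0)=c(1)$. Let $\Pi_s$ be parallel transport from $c(0)$ to $c(s)$, and put
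\[
w(s)=\Pi_s^{-1}c'(s),\qquad \ell(c)=\|w\|_{L^2},\qquad \tau(c)=\int_0^1w\,ds,\qquad a(c)=\frac{|\tau(c)|}{\ell(c)} .
\]
The \emph{defect} $\tau(c)$ is the gap between the ends of the development of $c$. It does not depend on the parametrization. A geodesic loop has $a=1$. In the frame $(\xi_\mu)$ one sees that loops in $N$ with $\ell\le\rho_0$ satisfy
\begin{equation}\label{eq:cubic}
|\tau|\le C\ell^3 .
\end{equation}
The same holds for short loops in $(M,g)$, with constants depending on $g$.

Let $\alpha=3/(2m+8)$, and fix $\bar a>0$ with $\bar a\le1/(24\sqrt m)$ and $(1+9\bar a^2)^2<2^\alpha$. Define
\[
\mathcal R(c)=\ell(c)\max\{1,\bar a/a(c)\}^{1/\alpha},\qquad
\rho=\rho(g)=\min\{\rho_0,\inf\nolimits_c\mathcal R(c)\},
\]
where $\mathcal R(c)=\infty$ if $\tau(c)=0$. Thus
\begin{equation}\label{eq:short}
|\tau(c)|\le\bar a\,\ell(c)\,(\ell(c)/\rho)^\alpha\qquad\text{whenever }\ell(c)<\rho .
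\end{equation}

\begin{lemma}[Extremal loops]\label{lem:extremal}
The radius $\rho$ is positive, and it is continuous along smooth families of metrics. If $\rho<\rho_0$, then $\rho=\mathcal R(\gamma)$ for a loop $\gamma$ of constant speed $L$, and one of the following holds.
\begin{enumerate}
\item $a(\gamma)>\bar a$, and $\gamma$ is a closed geodesic of length $\rho$.
\item $a(\gamma)=\bar a(L/\rho)^\alpha\le\bar a$. The open ball $U=B(\gamma(0),L/2)$ contains $\gamma$ and is simply connected.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:cubic}, $\mathcal R(c)\to\infty$ as $\ell(c)\to0$, locally uniformly in $g$. Under weak $H^1$ convergence of loops and smooth convergence of metrics, $\tau$ is continuous and $\ell$ is lower semicontinuous. This gives a minimizer and the lower semicontinuity of $\rho$. As an infimum of continuous functions, $\rho$ is also upper semicontinuous. Passing to constant speed does not increase $\mathcal R$.

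If $a(\gamma)>\bar a$, then $\mathcal R=\ell$ near $\gamma$, and (a) follows. Let $a(\gamma)\le\bar a$. If $\gamma$ leaves $U$, it consists of two minimizing geodesics. They meet at a corner at $\gamma(1/2)$, because $a(\gamma)<1$. Cutting this corner at scale $r$ shortens $\gamma$ by an amount proportional to $r$ and changes $\tau$ by $O(r^2)$. This would decrease $\mathcal R$, so $\gamma$ lies in $U$.

The group $\pi_1(U,\gamma(0))$ is generated by loops of length less than $L$. By \eqref{eq:short} there is no nonconstant geodesic loop of such a length. Curve shortening with fixed base point therefore contracts the generators within $U$.
\end{proof}

\begin{lemma}[Charts and Sobolev inequality]\label{lem:sobolev}
\leavevmode
\begin{enumerate}
\item Every $x\in M$ has a neighborhood $W_x$ with $B(x,\bar a\rho/16)\subset W_x\subset B(x,\bar a\rho/4)$ that is $2$-bi-Lipschitz to a Euclidean ball of radius $\bar a\rho/8$.
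\item Let $n=\lfloor m/2\rfloor+1$. Every section $T$ of a Euclidean vector bundle with metric connection satisfies
\[
|T(x)|\le C\sum_{j=0}^n\rho^{j-m/2}\|\na^jT\|_{L^2(W_x)} .
\]
In particular $\|\na^jh\|_\infty\le C\rho^{-m/2}\|h\|_f$ for $j<k-m/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Rescale so that $\rho=4$. Choose an orthonormal basis $(e_i)$ of $T_xM$, and put $p_i=\exp_x(e_i)$ and $u^i=-\operatorname{dist}(\cdot,p_i)$. Let $\beta$ be a path of length at most $3\bar a$ from $x$ to $y$. Take any minimizing geodesic from $y$ to $p_i$, with length $l$ and unit initial vector $q$.

Consider the loop that runs from $p_i$ back to $x$, then along $\beta$, and then along this geodesic. Its length is less than $3$. By \eqref{eq:short}, $|l\,\Pi_\beta^{-1}q-e_i|\le6\bar a$, and so $|\Pi_\beta^{-1}q-e_i|\le12\bar a$. The first variation formula for the distance now gives, almost everywhere,
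\[
|(u\circ\beta)'-\Pi^{-1}\beta'|\le12\sqrt m\,\bar a\,|\beta'|\le\tfrac12|\beta'| .
\]
Apply this to a minimizing geodesic from $x$ to $y$ followed by one from $y$ to $y'$. It follows that $u$ is $2$-bi-Lipschitz on the closed ball $\bar B(x,\bar a)$. By invariance of domain the image contains the ball of radius $\bar a/2$ about $u(x)$. Let $W_x$ be the preimage of that ball.

(b) First order Sobolev inequalities are preserved by bi-Lipschitz maps. Apply them successively to $|\na^{n-1}T|,\dots,|T|$, using Kato's inequality.
\end{proof}

For the next lemma let $h$ be a section of a Euclidean vector bundle $E\to M$ with metric connection. Write $\na^2h=H+K$ with $H$ symmetric and $K$ skew. For $\xi\in E$ define a vector $Z^\xi$ and endomorphisms $H^\xi,K^\xi$ by
\[
\langle Z^\xi,X\rangle=\langle\na_Xh,\xi\rangle,\quad
\langle H^\xi X,X'\rangle=\langle H(X,X'),\xi\rangle,\quad
\langle K^\xi X,X'\rangle=\langle K(X,X'),\xi\rangle .
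\]

\begin{lemma}[First variation formulas]\label{lem:variation}
Let $\gamma$ be a Lipschitz loop with velocity $v$. Let $\xi$ be a Lipschitz section of $E$ along $\gamma$ with $\xi(0)=\xi(1)$. Vary $\gamma$ in the direction $Z^\xi$, in one of two situations:
\begin{itemize}
\item $g$ is fixed; put $\iota=0$.
\item $E=f^*TN$, $g=f^*\g$, and $f$ varies in the direction $h$; put $\iota=1$.
\end{itemize}
Let $\zeta=\na_s\xi+\iota\,Tf.v$ and $y(s)=\Pi_s\int_s^1w$. Then
\begin{equation}\label{eq:var}
\tfrac12\p_t\ell^2=\int_0^1\langle Y,v\rangle\,ds,\qquad
\tfrac12\p_t|\tau|^2=\int_0^1\langle Y+\Omega y,\Pi_s\tau\rangle\,ds ,
\end{equation}
where $Y=H^\xi v+Z^\zeta$ and
\begin{align*}
\langle\Omega X,X'\rangle={}&\langle\na_XH(X',v)-\na_{X'}H(X,v),\xi\rangle+\langle K(X,X'),\zeta\rangle\\
&-\tfrac12\langle R^E(X,X')\na_vh+R^E(X,v)\na_{X'}h-R^E(X',v)\na_Xh,\xi\rangle\\
&+\iota\,\langle H(v,X),Tf.X'\rangle-\iota\,\langle H(v,X'),Tf.X\rangle .
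\end{align*}
\end{lemma}

\begin{proof}
Put $B_0X=Z^{Tf.X}$ and $B=\iota B_0-K^\xi$. Then $B+B^*=\p_tg$, so $\mathcal D_t=\na_t+B$ is a metric derivative along the variation. We have $\na_sZ^\xi=(H^\xi+K^\xi)v+Z^{\na_s\xi}$, and hence $\mathcal D_tv=Y$. Define $\Omega=[\mathcal D_t,\na_s]$. Differentiating parallel transport gives
\begin{equation}\label{eq:dev}
\mathcal D_tw(s)=\Pi_s^{-1}Y(s)+\Big(\int_0^s\Pi^{-1}\Omega\,\Pi\Big)w(s),
\end{equation}
which implies \eqref{eq:var}. It remains to compute $\Omega$. If $\dot\Gamma$ is the variation of the Levi-Civita connection, then
\[
\Omega=R(Z^\xi,v)+(\na_vK)^\xi+K^\zeta+\iota\big(\dot\Gamma(v,\cdot)-\na_vB_0-K^{Tf.v}\big).
\]

The Ricci identity for $\na h$ and the first Bianchi identity give
\begin{align*}
\na_XH(X',v)-\na_{X'}H(X,v)={}&\na_vK(X,X')-\na_{R(X,X')v}h\\
&+\tfrac12\big(R^E(X,X')\na_vh+R^E(X,v)\na_{X'}h-R^E(X',v)\na_Xh\big).
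\end{align*}
Also $\langle R(Z^\xi,v)X,X'\rangle=-\langle\na_{R(X,X')v}h,\xi\rangle$. This accounts for the first two lines of the formula.

Let $\iota=1$, and let $A=\na Tf$ be the second fundamental form. Differentiating $g(\na_vX,X')=\g(\na_v(Tf.X),Tf.X')$ in $t$, and $B_0$ along $v$, we find
\begin{align*}
\langle\dot\Gamma(v,X),X'\rangle&=\langle\na^2_{v,X}h+R^{\g}(h,Tf.v)Tf.X,Tf.X'\rangle+\langle A(v,X),\na_{X'}h\rangle,\\
\langle(\na_vB_0)X,X'\rangle&=\langle\na^2_{v,X'}h,Tf.X\rangle+\langle A(v,X),\na_{X'}h\rangle .
\end{align*}
The terms containing $A$ cancel in the difference. Since $2K(X,X')=R^{\g}(Tf.X,Tf.X')h$, the curvature term equals $2\langle K(X,X'),Tf.v\rangle$. The terms containing $K$ therefore add up to the cyclic sum of $\langle K(X,X'),Tf.v\rangle$. This sum vanishes by the Bianchi identity in $N$, and the third line remains.
\end{proof}

\section{Alignment of extremal loops}\label{sec:extremal}

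\subsection{Setting}\label{sec:normalized}

In this section $\gamma$ is a loop as in Lemma~\ref{lem:extremal}(b), with $x=\gamma(0)$ and $a=a(\gamma)$. We rescale the metric so that $L=1$. Then $U=B(x,1/2)$. Let $\mathcal C$ consist of $\gamma$ and all loops at $x$ with $\ell<1$. These loops lie in $U$, and \eqref{eq:short} becomes
\begin{equation}\label{eq:C}
|\tau(c)|\le a\,\ell(c)^{1+\alpha}\qquad(c\in\mathcal C).
\end{equation}

The directions used by $\gamma$ are recorded by the nonnegative symmetric endomorphism $D$ of $T_xM$ with
\[
D^2=\int_0^1w\otimes w\,ds .
\]
We have $|D|=1$, and $|SD|=\|Sw\|_{L^2}$ for linear maps $S$. Moreover $w=Du$ for some $u$ with $\|u\|_{L^2}^2\le m$. For a covariant tensor $T$, we write $T(D,\dots,D)$ for its composition with $D$ in every slot.

Consider a variation as in Lemma~\ref{lem:variation}, with $Y=\lambda v+Y_1$ for a constant $\lambda$. Suppose that $Y_1$ and $\Omega$ contribute at most $\mathcal N$ to each integral in \eqref{eq:var}. Then
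\begin{equation}\label{eq:logvar}
\p_t\log\ell=\lambda+O(\mathcal N),\qquad \p_t\log a=O(\mathcal N/a^2).
\end{equation}
If the metric is fixed, minimality of $\mathcal R(\gamma)$ forces $|\p_t\log\ell|\le\alpha^{-1}|\p_t\log a|$. Hence
\begin{equation}\label{eq:critical}
|\lambda|\le C\mathcal N/a^2\qquad\text{if }\iota=0 .
\end{equation}

\begin{lemma}[Selection of a factor]\label{lem:selection}
Let $P$ be a smooth field of orthogonal projections on $U$ with $|\na P|+|[R,P]|\le\eta$. Then the following hold at $x$.
\begin{enumerate}
\item $\min\{|PD|,|(I-P)D|\}\le C\eta/a$.
\item If in addition the restriction of the $4$-tensor $R$ to the range of $P$ has norm at most $\eta$ on $U$, then $|PD|\le C\eta/a^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Let $P_1=P$ and $P_2=I-P$, with ranges $V_1$ and $V_2$. By the symmetries of $R$ and the Bianchi identity, a component of $R$ is $O(\eta)$ unless its four arguments lie in the same $V_i$.

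The metric connection $\na'=P_1\na P_1+P_2\na P_2$ differs from $\na$ by an off-diagonal tensor of size $O(\eta)$. Its torsion is $O(\eta)$, and its curvature on $V_i$ is $P_iRP_i+O(\eta^2)$. Let $\Pi'$ be its parallel transport. For $c\in\mathcal C$ put
\[
w_i=\Pi_s'^{-1}P_ic',\qquad e_i=\|w_i\|_{L^2},\qquad \tau_i=\int_0^1w_i\,ds .
\]
The off-diagonal blocks of $\Pi_s^{-1}\Pi'_s$ are $O(\eta)$, and its diagonal blocks are $I+O(\eta^2)$. Therefore
\begin{equation}\label{eq:compare}
|P_2\tau-\tau_2|\le C\eta(e_1+\eta),\qquad |P_1\tau-\tau_1|\le C\eta(e_2+\eta).
\end{equation}

\emph{Step 1: shrinking one component.} Deform $c\in\mathcal C$ by
\[
\p_\sigma c(s)=Z(s):=-\Pi'_s\int_0^s(w_1-\tau_1).
\]
This is a smooth vector field on the Hilbert manifold of loops in $U$ based at $x$. It takes values in $V_1$, and $|Z|\le e_1$. We have $\na'_\sigma c'=\na'_sZ+O(\eta e_1|c'|)$. The curvature $R'(Z,c')$ is $O(\eta e_1|c'|)$ on $V_2$. The analogue of \eqref{eq:dev} for $\na'$ thus gives
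\[
\tfrac12\p_\sigma e_1^2=-e_1^2+|\tau_1|^2+O(\eta e_1^2),\qquad
\|\p_\sigma w_2\|_{L^2}\le C\eta e_1 .
\]

Run the deformation as long as $e_1>\max\{2|\tau_1|,C_1\eta\}$, where $C_1$ is large. During this time $\p_\sigma e_1\le-e_1/2$, and $\ell^2=e_1^2+e_2^2$ strictly decreases. The vector field is bounded, and the based loops with $\ell\le\ell_1<1$ form a complete set. So the deformation exists, stays in $\mathcal C$, and stops after finite time. The final loop $\tilde c\in\mathcal C$ satisfies
\begin{equation}\label{eq:end}
\tilde e_1\le\max\{2|\tilde\tau_1|,C_1\eta\},\qquad \|\tilde w_2-w_2\|_{L^2}\le C\eta e_1 .
\end{equation}

\emph{Step 2: an inequality for each component.} By \eqref{eq:C}, \eqref{eq:compare}, and \eqref{eq:end} we have $\tilde e_1\le2\bar a\,\ell(\tilde c)+C\eta$. Hence $\tilde e_1\le3\bar a\,e_2+C\eta$ and $\ell(\tilde c)\le(1+9\bar a^2)^{1/2}e_2+C\eta$. Applying \eqref{eq:C} to $\tilde c$ gives the case $i=2$ of
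\begin{equation}\label{eq:factor}
|\tau_i|\le(1+9\bar a^2)\,a\,e_i^{1+\alpha}+C\eta\qquad(c\in\mathcal C).
\end{equation}
The case $i=1$ follows by symmetry. Applying that case to $\tilde c$ improves \eqref{eq:end} to $\tilde e_1\le C\eta$.

\emph{Step 3: proof of (a).} Take $c=\gamma$, so that $e_1^2+e_2^2=1$. By symmetry let $e_1\le e_2$. Since $|P_1D|\le e_1+C\eta$, it suffices to bound $e_1$, and we may assume $e_1\ge\eta$. Then $\ell(\tilde\gamma)\le e_2+C\eta e_1$. From \eqref{eq:C}, \eqref{eq:compare}, and \eqref{eq:end} we get
\[
|P_2\tau(\gamma)|\le|\tau(\tilde\gamma)|+C\eta e_1\le a\,e_2+C\eta e_1 .
\]
By \eqref{eq:factor}, $|P_1\tau(\gamma)|\le\theta a\,e_1+C\eta$ with $\theta=(1+9\bar a^2)2^{-\alpha/2}<1$. Square and add, using $|\tau(\gamma)|=a$. The result is
\[
(1-\theta^2)\,a^2e_1^2\le Ca\eta e_1+C\eta^2 ,
\]
so $e_1\le C\eta/a$.

\emph{Step 4: proof of (b).} Now $R'(Z,c')$ is $O(\eta e_1|c'|)$ on $V_1$ as well. Since $\int\Pi_s'^{-1}\na'_sZ\,ds=0$, it follows that $|\p_\sigma\tau_1|\le C\eta e_1$. Hence $|P_1\tau(\gamma)|\le\tilde e_1+C\eta\le C\eta$. By (a), either $|P_1D|\le C\eta/a$, or $a\le C\eta+|P_2D|\le C\eta/a$. In the second case $|P_1D|\le1\le C\eta/a^2$.
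\end{proof}

\begin{corollary}[First order alignment]\label{cor:first}
Assume the bounds below on $U$. The conclusions hold at $x$.
\begin{enumerate}
\item If $\theta$ is a one-form with $|\na\theta|+|R\cdot\theta|\le\beta$, then $|\theta(D)|\le C\beta/a^2$.
\item If $S$ is a symmetric endomorphism field with $|\na S|+|[R,S]|\le\beta$, then $|(S-\lambda)D|\le C\beta/a$ for some $\lambda\in\R$.
\item If $u$ is a function with $|\na^3u|+|\na^4u|\le\beta$, then $|(\na^2u)D|\le C\beta/a^3$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We may assume $|\theta(x)|>2\beta$. Apply Lemma~\ref{lem:selection}(b) to the projection onto $\theta^\sharp$, with $\eta=C\beta/|\theta(x)|$. The restriction of $R$ to a line vanishes.

(b) Let $\lambda_1\le\dots\le\lambda_m$ be the eigenvalues of $S(x)$, and let $\Delta_i=\lambda_{i+1}-\lambda_i$. Then $S(x)=\lambda_1+\sum_i\Delta_iP_i$, where $P_i$ is the spectral projection for the eigenvalues above $\lambda_i$. If $\Delta_i>4\beta$, the gap persists on $U$. So $P_i$ extends smoothly, with $|\na P_i|+|[R,P_i]|\le C\beta/\Delta_i$. By Lemma~\ref{lem:selection}(a), $\Delta_iP_iD$ is within $C\beta/a$ of $0$ or of $\Delta_iD$. This is trivial if $\Delta_i\le4\beta$. Sum over $i$.

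(c) By the Ricci identity, (b) applies to $S=\na^2u$ and yields some $\lambda$. Use Lemma~\ref{lem:variation} with $E=\R$, $h=u$, $\xi=1$, and $\iota=0$. Then $\|Y-\lambda v\|_{L^2}\le C\beta/a$ and $|\Omega|\le C\beta$. By \eqref{eq:critical}, $|\lambda|\le C\beta/a^3$.
\end{proof}

Part (b) has an error of the size of $\na S$. We now show that the error has the size of $\na^2S$ if $D$ is inserted in every slot.

Let $0<\ep\le1$. Let $E\to U$ be a Euclidean bundle of rank $d$ with a metric connection and an orthonormal frame $(\xi_\mu)$ such that $|\na\xi_\mu|+|R^E|\le C\ep^2$. For an $E$-valued symmetric $2$-tensor $H$ define the seminorm
\[
[H]=\min_{\lambda\in E_x}|(H-\lambda g)(D,D)|+|\na H(D,D,D)|,
\]
evaluated at $x$. We also view $H$ as an $E$-valued endomorphism.

\begin{theorem}[Second order alignment]\label{thm:second}
Let $\ep\le\eta\le1$ and $\delta>0$. Let $P$ be a field of orthogonal projections of rank $r\ge1$ on $U$, and let $H=PHP$. Assume that $|(I-P)D|\le\eta$ at $x$, and that on $U$
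\[
|\na^jP|\le\eta^j\quad(1\le j\le r+2),\qquad
|\na^jH|\le\delta\eta^{j-2}\quad(0\le j\le r+2).
\]
Then $[H]\le C\delta a^{-2r-4}$.
\end{theorem}

\begin{proof}
We use induction on $r$. Write $V$ for the range of $P$ and $P^\perp=I-P$. Since $\na P$ is off-diagonal,
\begin{equation}\label{eq:offdiag}
|\na P(D,D,D)|\le2|\na P|\,|P^\perp D| .
\end{equation}

\emph{Step 1: the trace.} Let $\phi=r^{-1}\Tr H$, a section of $E$. By the Ricci identity, the one-forms $\langle\na\phi,\xi_\mu\rangle$ satisfy the hypothesis of Corollary~\ref{cor:first}(a) with $\beta=C\delta$. So $|\na\phi(D)|\le C\delta/a^2$. Take $\lambda=\phi(x)$ and use \eqref{eq:offdiag} to get
\[
[\phi P]\le|\phi|\,|P^\perp D|^2+|\na\phi(D)|+2|\phi|\eta^2\le C\delta/a^2 .
\]
This settles the case $r=1$. For $r\ge2$ we subtract $\phi P$ and enlarge $\delta$ by a constant factor. From now on $H$ is traceless.

\emph{Step 2: normalization.} Put
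\[
\sigma=\min\big\{(\delta/|H(x)|)^{1/2},\ \delta/|\na H(x)|\big\}\ge\eta .
\]
If $\sigma\ge ca^3$, then $[H]\le C\delta a^{-6}$ and we are done. So let $\sigma<ca^3$, with $c$ small. In particular $|PD|\ge1/2$.

Call a tensor field \emph{slow} if its $j$-th derivative is bounded by $C\sigma^j$ on $U$ for $0\le j\le r+1$. The fields
\[
P,\qquad \hat H=\sigma^2H/\delta,\qquad \hat T=\sigma\na H/\delta,\qquad Q(X,X')=\langle\hat T(X),\hat T(X')\rangle
\]
are slow; here $X$ occupies the derivative slot of $\hat T$. At $x$ we have $\max\{|\hat H|,|\hat T|\}=1$. Let $B$ be the triple consisting of
\[
\hat H,\qquad PQP-r^{-1}\Tr(PQP)P,\qquad X\mapsto P\,\hat T(P^\perp X)\,P .
\]
It is a slow field of linear maps from $F=E\oplus\R\oplus(V^\perp\otimes E)$ to the traceless symmetric endomorphisms of $V$. The third entry is traceless because $\Tr(PH)=0$ and $\na P$ is off-diagonal.

\emph{Step 3: $|B(x)|\ge\kappa$ for a constant $\kappa>0$.} Suppose $|B(x)|<\kappa$, with $\kappa$ small. Then $|\hat T(x)|=1$, that is, $\Tr Q(x)=1$. Differentiating $H=PHP$ gives $\hat T=P\hat TP+O(|\hat H|)$. So at $x$ we have $\hat T(X)=P\hat T(PX)P+O(\kappa|X|)$, and hence $Q=r^{-1}P+O(\kappa)$.

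The function $u=|\hat H|^2/(2\sigma^2)$ satisfies $\na^2u=Q+O(|\hat H|)$ and $|\na^3u|+|\na^4u|\le C\sigma$. By Corollary~\ref{cor:first}(c),
\[
\frac1{2r}-C\kappa\le|(\na^2u)D|\le C\sigma/a^3 .
\]
This is impossible if $\kappa$ and $c$ are small.

\emph{Step 4: a smaller subbundle.} Apply Lemma~\ref{lem:splitting} to $(P,B)$. We first exclude its alternative (b).

The Ricci identity gives $|[R,P]|\le C\sigma^2$. As in the proof of Lemma~\ref{lem:selection}, all mixed components of $R$ are then $O(\sigma^2)$. So for unit vectors $X,X'\in V$ the curvature at $(X,X')$ acts on $V^\perp$, and thus on $F$, with norm $O(\sigma^2)$. Let $R_V$ be the restriction of $R$ to $V$. The Ricci identity for $B$ now gives $|[R_V,B]|\le C\sigma^2$. Under alternative (b) this would imply $|R_V|\le C\sigma^2$ on $U$. Lemma~\ref{lem:selection}(b) would then give $1/2\le|PD|\le C\sigma/a^2$, which is false.

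Hence there is a slow projection $P'$ onto a proper nonzero subbundle of $V$. By Lemma~\ref{lem:selection}(a), after replacing $P'$ by $P-P'$ if necessary, $P''=I-P'$ satisfies
\[
|P''D|\le C\sigma/a .
\]
The pair consisting of $P'$ and $H'=P'HP'$ fulfills the hypotheses of the theorem with $\eta'=C\sigma/a$, $\delta'=C\delta/a^2$, and rank at most $r-1$. By induction, $[H']\le C\delta a^{-2r-4}$.

\emph{Step 5: the remainder.} Apply Corollary~\ref{cor:first}(b) to the components $\langle H,\xi_\mu\rangle$, with $\beta=C\delta/\sigma$. This yields $\lambda\in E_x$ with
\[
|(H-\lambda)D|\le C\delta/(\sigma a),\qquad |\lambda|+|H|\le C\delta/\sigma^2 .
\]
Now $H-H'=P''H+HP''-P''HP''$. Therefore
\[
|(H-H')(D,D)|\le2|P''D|\,|(H-\lambda)D|+(2|\lambda|+|H|)\,|P''D|^2\le C\delta/a^2 .
\]
In $\na(H-H')(D,D,D)$, every term containing $\na H$ also contains a factor $P''D$. Such a term is at most $C(\delta/\sigma)(\sigma/a)$. The remaining terms are bounded by
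\[
C|\na P''|\,\big(|(H-\lambda)D|+|H|\,|P''D|\big)+C|\lambda|\,|\na P''(D,D,D)|\le C\delta/a,
\]
where we used \eqref{eq:offdiag} for $P'$. So $[H-H']\le C\delta/a^2$.
\end{proof}

\section{Completeness}

From now on $f$ denotes a path of immersions, $h=\p_tf$, and $b_j=\|\na^jh\|_\infty$.

\begin{theorem}[Evolution of the flatness radius]\label{thm:apriori}
In any dimension $m$, the function $\log\rho(f^*\g)$ is locally Lipschitz along every smooth path of immersions, and almost everywhere
\[
|\p_t\log\rho|\le C\rho^3\sum_{j=0}^{m+4}b_j .
\]
For $N=\R^d$ the term $j=0$ may be omitted.
\end{theorem}

\begin{proof}
Let $b(t)$ denote the right-hand side. As $\rho$ is continuous, it suffices to show for each $t$ that
\begin{equation}\label{eq:dini}
\log\rho(t')\le\log\rho(t)+b(t)|t'-t|+o(|t'-t|).
\end{equation}
This is trivial if $\rho(t)=\rho_0$. Otherwise let $\gamma$ be the loop from Lemma~\ref{lem:extremal}, and let $\ep\le\rho$ be its length. We construct a variation of $\gamma$ that serves as a competitor at nearby times.

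The variations below are linear in $h$, so we normalize the sum of the $b_j$ in the statement to be $1$. Rescale $\g$ by $\ep^{-2}$. Then $\gamma$ has length $1$ and
\[
|\na^jh|\le\ep^{j-1} .
\]
On $B(\gamma(0),1)$ the bundle $E=f^*TN$ has a frame $(\xi_\mu)$ with $|\na\xi_\mu|+|R^E|\le C\ep^2$. Let $\bar\Pi$, $\bar w$, $\bar\tau$ be the parallel transport, developed velocity, and defect of $f\circ\gamma$ in $N$. By \eqref{eq:cubic}, $|\bar\tau|\le C\ep^2$.

(a) \emph{Suppose $\gamma$ is a closed geodesic with $a(\gamma)>\bar a$.} We keep $\gamma$ fixed. For a smooth periodic section $\psi$ of $E$ along $\gamma$, the mean of $\langle\na_s\psi,\xi_\mu\rangle$ is $O(\ep^2\|\psi\|_\infty)$. If $\rho_0$ is small, this gives
\[
\|\na_s\psi\|_\infty\le C\big(\|\na_s^2\psi\|_\infty+\ep^2\|\psi\|_\infty\big).
\]
Along a geodesic, $\na_s^jh=\na^jh(v,\dots,v)$. Taking $\psi=h$, then $\na_s^2h$, and then $\na_sh$, we obtain in turn
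\[
|\na_sh|\le C\ep,\qquad|\na_s^3h|\le C\ep^3,\qquad|\na_s^2h|\le C\ep^3 .
\]
Therefore
\[
\p_t\log\ell=\int_0^1\langle\na_sh,Tf.v\rangle\,ds=\langle\na_sh(0),\bar\tau\rangle+O(\ep^3)=O(\rho^3).
\]
For $N=\R^d$ the term $\ep^2\|\psi\|_\infty$ is absent. This is the only place in the proof where $b_0$ is used.

(b) \emph{Suppose $a=a(\gamma)\le\bar a$.} We are in Setting~\ref{sec:normalized}. Put $D_s=\Pi_sD\Pi_s^{-1}$ and $|T|_D=\sup_s|T(D_s,\dots,D_s)|$.

Let $H$ be the symmetric part of $\na^2h$, and put $\mathcal N=\ep^3a^{-2m-4}$. Theorem~\ref{thm:second} with $P=I$, $\eta=\ep$, and $\delta=\ep^3$ gives $[H]\le C\mathcal N$. Let $\lambda$ attain the minimum in $[H]$, so that $|\lambda|\le C\ep$. Extend $\lambda$ along $\gamma$ by parallel transport.

Since $|\na^2H|\le\ep^3$, we get $|\na H|_D\le C\mathcal N$. Integrating along $\gamma$ and using $w=Du$ then bounds $H-\lambda g$. Corollary~\ref{cor:first}(a), applied to $\langle\na h,\xi_\mu\rangle$, bounds $\na h$. Altogether
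\begin{equation}\label{eq:aligned}
|H-\lambda g|_D+|\na H|_D\le C\mathcal N,\qquad |\na h|_D\le C\ep/a^2,\qquad |K|\le\ep .
\end{equation}

In \eqref{eq:var} the tensors $\na h$, $H$, and $\na H$ are evaluated only on the vectors $v$, $y$, and $\Pi_s\tau$. We have $v=D_s\Pi_su$ with $\|u\|_{L^2}\le C$, and $v$ occurs at most twice in each term. The vectors $y$ and $\Pi_s\tau$ are images under $D_s$ of bounded vectors. So these tensors enter \eqref{eq:var} only through the seminorm $|\cdot|_D$. We use this for two variations.

First take $\iota=0$ and $\xi=\xi_\mu$, so that $|\zeta|\le C\ep^2$. Then $Y=\langle\lambda(0),\xi_\mu(x)\rangle v+Y_1$. By \eqref{eq:aligned}, $Y_1$ and $\Omega$ contribute at most $C\mathcal N$. Now \eqref{eq:critical} gives $|\lambda|\le C\mathcal N/a^2$, and hence
\[
|H|_D\le C\mathcal N/a^2 .
\]

Next take $\iota=1$ and
\[
\xi(s)=-\bar\Pi_s\int_0^s(\bar w-\bar\tau).
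\]
Then $\xi(0)=\xi(1)=0$ and $|\xi|\le1$, and $\zeta=\bar\Pi_s\bar\tau$ is $O(\ep^2)$. All terms in \eqref{eq:var} are now bounded by $C\mathcal N/a^2$. By \eqref{eq:logvar},
\[
|\p_t\log\ell|+|\p_t\log a|\le C\ep^3a^{-2m-8}.
\]
In the original scale $a=\bar a(\ep/\rho)^\alpha$ with $\alpha=3/(2m+8)$. So the right-hand side equals $C\rho^3$, which proves \eqref{eq:dini}.
\end{proof}

\subsection{The metric on Sobolev immersions}\label{sec:strong}

Let $k>m/2+1$. Embed $N$ as a closed submanifold of some $\R^q$, and write $\|\cdot\|_k$ for a fixed norm on $H^k(M,\R^q)$. Extend the connection of $TN$ to $N\times\R^q$.

We use two facts from \cite[Theorem~2.3 and Lemma~A.5]{BHM20}. First, multiplication $H^{s_1}\times H^{s_2}\to H^s$ is bounded if $s_1+s_2\ge0$, $\min\{s_1,s_2\}\ge s$, and $s_1+s_2-s>m/2$. Second, composition with a smooth map is smooth on $H^s$ for $s>m/2$. They imply that $(f,h)\mapsto\na^jh\in H^{k-j}$ is smooth on $T\Imm^k(M,N)$. So $G$ is a smooth Riemannian metric on $\Imm^k(M,N)$.

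In coordinates on $M$ put $z=(f,\p f)$ and $\omega=(h,\p h)$. For $j\le k$, the difference $\na^jh-\p^jh$ is a sum of terms
\[
\Phi(z)\,\p^{\beta_1}z\cdots\p^{\beta_l}z\,\p^\beta\omega,\qquad
|\beta_1|+\dots+|\beta_l|+|\beta|\le k-1,\quad|\beta|\le k-2,
\]
with smooth $\Phi$. Suppose that $f$ is bounded in $C^1$ and that $f^*\g$ is bounded below. By the Gagliardo--Nirenberg and H\"older inequalities, the $L^2$ norm of such a term is at most
\[
C\big((1+\|f\|_k)\|h\|_{C^1}\big)^{1-\vartheta}\|h\|_k^\vartheta,\qquad\vartheta=|\beta|/(k-1)<1 .
\]
Young's inequality gives
\begin{equation}\label{eq:tame}
\|h\|_k\le C\|h\|_f+C(1+\|f\|_k)\|h\|_{C^1},\qquad
\|h\|_f\le C(1+\|f\|_k)\|h\|_k ,
\end{equation}
with $C$ depending on these bounds. By interpolation, $\|\cdot\|_f$ and $\|\cdot\|_k$ are equivalent for each $f$. Thus $G$ is a strong metric. It has a smooth geodesic spray, and its distance induces the manifold topology \cite{Lang}.

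\begin{lemma}[Uniform bounds]\label{lem:bounds}
Let $k>m/2+1$, let $f_0$ be a smooth immersion, and let $\Lambda,\rho_1>0$. Let $\mathcal S$ be the set of end points of smooth paths that start at $f_0$, have length at most $\Lambda$, and satisfy $\rho\ge\rho_1$ throughout. Then there is a constant $C'$ such that on the $H^k$ closure of $\mathcal S$
\[
\|f\|_k\le C',\qquad C'f^*\g\ge f_0^*\g,\qquad \|h\|_k/C'\le\|h\|_f\le C'\|h\|_k .
\]
\end{lemma}

\begin{proof}
Along such a path $b_0+b_1\le C'\|h\|_f$, by Lemma~\ref{lem:sobolev}. Since $|\p_tg|_g\le2b_1$, the metrics $g$ are uniformly equivalent to $f_0^*\g$. Since $N$ is complete, the images of $f$ stay in a fixed compact set. So $f$ is bounded in $C^1$, and $\|h\|_{C^1}\le C'\|h\|_f$.

Now \eqref{eq:tame} gives $\|h\|_k\le C'(1+\|f\|_k)\|h\|_f$ for every tangent vector $h$. Gronwall's inequality bounds $\|f\|_k$, and the equivalence of norms follows. All three bounds pass to the closure.
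\end{proof}

\begin{theorem}[Completeness]\label{thm:complete}
Let $m\le6$ and $k>\frac32m+4$.
\begin{enumerate}
\item $(\Imm^k(M,N),G)$ is metrically and geodesically complete.
\item Any two points in the same component are joined by a minimizing geodesic.
\item The geodesic equation is globally well posed on $\Imm^l(M,N)$ for every integer $l\ge k$, and on the space of smooth immersions.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:apriori} and Lemma~\ref{lem:sobolev}, smooth paths satisfy
\begin{equation}\label{eq:lipschitz}
|\p_t\log\rho|\le C\rho^{3-m/2}\|h\|_f\le C\|h\|_f .
\end{equation}
The rest of the proof uses only the outer inequality in \eqref{eq:lipschitz}. Every metric ball is contained in one centered at a smooth immersion. Paths in $\Imm^k$ can be approximated by smooth paths. Hence the conclusions of Lemma~\ref{lem:bounds} hold on every metric ball.

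(a) A Cauchy sequence lies in a metric ball, and so do almost minimizing paths between its terms. It is therefore a Cauchy sequence in $H^k(M,\R^q)$. Its limit is an immersion into $N$, and the convergence holds for the geodesic distance. For strong metrics, metric completeness implies geodesic completeness \cite[VIII, Proposition~6.5]{Lang}.

(b) An energy minimizing sequence $f_n$ of paths with the given end points stays in a metric ball. So it is bounded in $H^1([0,1],H^k(M,\R^q))$. A subsequence converges weakly there, and strongly in $C([0,1],H^{k-1})$. The limit $f$ is a path in $\Imm^k(M,N)$ with the same end points.

By the multiplication property in \ref{sec:strong}, the operators $\na^j\colon H^{k-1}\to H^{k-1-j}$ with $j\le k$ depend norm continuously on the immersion in the $H^{k-1}$ topology. Hence $\na^j\p_tf_n\to\na^j\p_tf$ weakly in $L^2([0,1],H^{-1})$. This sequence is bounded in $L^2([0,1]\times M)$, so it converges weakly there as well. The fiber metrics and volume densities converge uniformly. Thus the energy is lower semicontinuous along the sequence. So $f$ is a minimizer, and hence a geodesic.

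(c) We use the argument of \cite[Theorem~12.1]{EM70}; see also \cite{Br17} and \cite[Appendix~B]{BHM20}. The geodesic flow $\Fl_t$ on $T\Imm^k(M,N)$ is smooth and commutes with smooth reparametrizations. Let $h\in T\Imm^{k+j}(M,N)$. Let $\varphi_\theta$, $\theta\in\R^j$, be the composition of the flows of smooth vector fields $X_1,\dots,X_j$ on $M$.

The map $\theta\mapsto h\circ\varphi_\theta$ is of class $C^j$ with values in $H^k$. The same then holds for $\Fl_t(h)\circ\varphi_\theta=\Fl_t(h\circ\varphi_\theta)$. Differentiating at $\theta=0$ shows that all derivatives of $\Fl_t(h)$ of order at most $j$ lie in $H^k$. By the chain rule they depend smoothly on $(t,h)$.
\end{proof}

\section{Special cases}

In Euclidean space one gains half a power of $\rho$ in the Sobolev inequality, and with it one more dimension. We use Landau's inequality along geodesics, which gives
\begin{equation}\label{eq:landau}
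b_j^2\le Cb_{j-1}b_{j+1}\qquad(j\ge1)
\end{equation}
for every immersion.

\begin{corollary}[Flat ambient space]\label{cor:flat}
The conclusions of Theorem~\ref{thm:complete} hold for $N=\R^d$, $m\le7$, and $k>\frac32m+5$.
\end{corollary}

\begin{proof}
Let $\Delta=\min\{1,\diam(M,g)\}$. Then $\Delta\ge c\rho$ by Lemma~\ref{lem:sobolev}(a). Fix $x\in M$ and a minimizing geodesic of length $\Delta/2$ starting at $x$. On it choose points $x_0=x,x_1,\dots,x_J$ with spacing $\bar a\rho/32$, where $J+1$ is comparable to $\Delta/\rho$. The sets $W_{x_i}$ have bounded overlap.

For a function $u\ge0$ let $\bar u_i$ be its mean over $B(x_i,\bar a\rho/32)$. The Poincar\'e inequality on $W_{x_i}$ gives $|\bar u_{i+1}-\bar u_i|\le C\rho^{1-m/2}\|du\|_{L^2(W_{x_i})}$. Comparing $\bar u_0$ with the smallest $\bar u_i$, we find
\[
\bar u_0\le C\rho^{-m/2}(J+1)^{-1/2}\|u\|_{L^2}+C\rho^{1-m/2}J^{1/2}\|du\|_{L^2}
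\le C\rho^{(1-m)/2}\Delta^{-1/2}\|u\|_{H^1}.
\]
Also $\rho^{-m/2}\|u\|_{L^2(W_x)}\le C\bar u_0+C\rho^{1-m/2}\|du\|_{L^2}$. Take $u=|\na^jh|$ and insert this into Lemma~\ref{lem:sobolev}(b). It follows that
\[
b_j\le C\rho^{(1-m)/2}\Delta^{-1/2}\|h\|_f\qquad(j<k-m/2).
\]

If $\Delta<1$, apply \eqref{eq:landau} to $h-h(x)$, which is bounded by $\Delta b_1$. This gives $b_1\le C\Delta b_2$, and inductively $b_j\le C\Delta b_{j+1}$ for all $j\ge1$. So in all cases
\[
b_j\le C\rho^{(1-m)/2}\|h\|_f\qquad(1\le j\le m+4).
\]
Theorem~\ref{thm:apriori} now yields $|\p_t\log\rho|\le C\rho^{(7-m)/2}\|h\|_f\le C\|h\|_f$. This is the inequality on which the proof of Theorem~\ref{thm:complete} rests.
\end{proof}

In higher dimensions a path of finite length can leave the space only if its maximal speed in $N$ fails to be integrable in time.

\begin{corollary}[Arbitrary dimension]\label{cor:all}
Let $m$ be arbitrary, let $n\ge\max\{m+4,\,m(m+4)/6\}$ be an integer, and let $k>n+m/2$. Let $f\colon[0,T)\to\Imm^k(M,N)$ be a $C^1$ path of finite length with
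\[
\int_0^T\|\p_tf\|_{L^\infty}\,dt<\infty .
\]
Then $f(t)$ converges in $\Imm^k(M,N)$ as $t\to T$. If $f$ is a geodesic and $T<\infty$, it extends beyond $T$.
\end{corollary}

\begin{proof}
By \eqref{eq:landau} and Lemma~\ref{lem:sobolev}, for $j\le m+4$,
\[
b_j\le Cb_0^{1-j/n}b_n^{j/n}\le C\rho^{-3}(b_0+\|h\|_f).
\]
So $|\p_t\log\rho|\le C(b_0+\|h\|_f)$ along smooth paths. Prepend to $f$ a path starting at a smooth immersion, and approximate by smooth paths on compact time intervals. Then Lemma~\ref{lem:bounds} applies uniformly on $[0,T)$. Hence $\int_0^T\|\p_tf\|_k\,dt<\infty$, and the limit is an immersion.

The spray of a strong metric is bounded near any foot point on vectors of bounded length. So a geodesic whose foot point converges can be continued.
\end{proof}

\appendix
\section{Slowly varying common eigenspaces}

We use the notation of the proof of Theorem~\ref{thm:second}. Thus $U=B(x,1/2)$ is simply connected, $V$ is the range of a projection field $P$ of rank $r\ge2$, and $F=E\oplus\R\oplus(V^\perp\otimes E)$.

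\begin{lemma}[Splitting or rigidity]\label{lem:splitting}
Let $B$ be a field of linear maps from $F$ to the traceless symmetric endomorphisms of $V$. Assume that $\kappa\le|B(x)|\le\Lambda$, and that $|\na^jP|+|\na^jB|\le\Lambda\sigma^j$ on $U$ for $1\le j\le r+1$. There are constants $c,C$, depending only on $m,d,\kappa,\Lambda$, such that for $\sigma\le c$ one of the following holds.
\begin{enumerate}
\item There is a smooth field $P'$ of orthogonal projections onto a proper nonzero subbundle of $V$ with $|\na^jP'|\le C\sigma^j$ for $1\le j\le r+1$.
\item At every point of $U$, every algebraic curvature tensor $\mathcal K$ on $V$ satisfies $|\mathcal K|\le C|[\mathcal K,B]|$.
\end{enumerate}
Here $[\mathcal K,B]$ is the tensor $(X,X',\phi)\mapsto[\mathcal K(X,X'),B(\phi)]$.
\end{lemma}

\begin{proof}
In orthonormal frames adapted to $V$, the values of $B$ lie in a fixed representation of $\mathcal G=O(r)\times O(m-r)\times O(d)$. They stay within $C\sigma$ of the orbit of $B(x)$. The set $\{\kappa\le|B_0|\le\Lambda\}$ is compact. So it suffices to prove the claim when all values of $B$ lie in a small invariant neighborhood of one orbit $\mathcal GB_0$, with $B_0\ne0$.

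Suppose first that the endomorphisms $B_0(\phi)$ have a common eigenvector. Let $P_0$ be the projection onto the corresponding common eigenspace. This space is proper, because $B_0$ is traceless and nonzero. There are only finitely many common eigenspaces, and the stabilizer of $B_0$ permutes them. Hence $\mathcal G(B_0,P_0)\to\mathcal GB_0$ is a finite covering.

Pull this covering back under the equivariant retraction of a tubular neighborhood onto $\mathcal GB_0$, and then under $B$. We obtain a finite covering of $U$. It has a section $P'$, because $U$ is simply connected. Locally $P'$ is a smooth function of $(P,B)$ that commutes with infinitesimal changes of frame. The chain rule therefore gives the bounds in (a).

Suppose now that there is no common eigenvector. We claim that $[\mathcal K,B_0]=0$ implies $\mathcal K=0$. Then (b) follows by continuity.

Assume $\mathcal K\ne0$. Choose a subspace $V_1$ on which the skew maps $\mathcal K(X,X')$ act irreducibly and nontrivially. By the Bianchi identity, $\mathcal K$ is the sum of curvature tensors on $V_1$ and on $V_1^\perp$. The ranges of the maps $\mathcal K(X,X')$ with $X,X'\in V_1$ therefore span $V_1$. Each $B_0(\phi)$ commutes with these maps, so it preserves their ranges and hence $V_1$. Being symmetric, it is scalar on the irreducible space $V_1$. So $V_1$ consists of common eigenvectors, a contradiction.
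\end{proof}

\end{document}
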